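\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, amsthm, mathtools, enumitem}
\usepackage[mathscr]{euscript}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{itemsep=0.25em}

\newcommand\cB{\mathscr{B}}
\newcommand\cC{\mathscr{C}}
\newcommand\cD{\mathscr{D}}
\newcommand\cF{\mathscr{F}}
\newcommand\cL{\mathscr{L}}
\newcommand\cO{\mathscr{O}}
\newcommand\cP{\mathscr{P}}
\newcommand\cT{\mathscr{T}}
\def\bC{\mathbf{C}}
\def\bD{\mathbf{D}}
\def\bF{\mathbf{F}}
\def\bP{\mathbf{P}}
\def\bQ{\mathbf{Q}}
\def\bR{\mathbf{R}}
\def\bZ{\mathbf{Z}}
\def\bx{\mathbf{x}}
\newcommand\frb{\mathfrak{b}}
\newcommand\frg{\mathfrak{g}}
\newcommand\frn{\mathfrak{n}}
\def\sfF{\mathsf{F}}
\def\sfG{\mathsf{G}}
\def\sfS{\mathsf{S}}
\def\sfw{\mathsf{w}}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newcommand{\ush}{\mu\mathrm{sh}}
\newcommand{\uhom}{\mu\mathrm{hom}}
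\newcommand{\sHom}{\mathscr{H}\!\mathit{om}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\Shv}{Shv}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Nilp}{Nilp}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hecke}{Hecke}
\DeclareMathOperator{\SSup}{SS}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\LS}{LS}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\IndCoh}{IndCoh}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Res}{Res}
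\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\irreg}{\mathrm{irreg}}
\newcommand{\taut}{\mathrm{taut}}

\title[Betti Langlands for generically regular microsheaves]{Betti geometric Langlands for generically regular microsheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We compute the category of microsheaves on the generically regular part of the global nilpotent cone. For every curve and every adjoint group, and with integer coefficients, it is the tempered spectral side of the Betti geometric Langlands correspondence. The equivalence is local on the curve: Higgs fields that are regular outside an open set correspond to local systems on that open set. The proof does not use the de Rham correspondence. Its main step is a K\"unneth formula for microlocal Hom in the presence of hyperbolic symmetry.
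\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
A nilpotent sheaf on the moduli stack of $G$-bundles is anti-tempered precisely when its singular support contains no generically regular Higgs field. This was proved by F\ae rgeman and Raskin \cite{FR25} in characteristic zero, and by Taylor \cite{Ta26} over the integers. It describes the kernel of microlocalization to the generically regular locus. In this paper we determine the target.

Let $X$ be a smooth connected projective complex curve, and let $G$ be a complex semisimple group of adjoint type. Let $k$ be either $\bZ$ or a field. Let $\sfG$ be the Langlands dual group over $k$, and put $\Rep(\sfG) \coloneqq \Ind\Perf(B\sfG)$.

For a subset $V \subset X$ that is open in the analytic topology, let $\Omega_V \subset T^*\Bun$ be the open set of Higgs fields that are generically regular and are regular at every point outside $V$. Let $\ush_{\Nilp}(\Omega_V)$ be the category of microsheaves of $k$-modules on $\Omega_V$ supported on the global nilpotent cone. Our main result, Theorem \ref{Main}, is that
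\begin{enumerate}
\item\label{Result1} for every open $V \subset X$, Whittaker coefficients give an equivalence with factorization homology
\[\ush_{\Nilp}(\Omega_V) \; \simeq \; \int_V \Rep(\sfG).\]
\end{enumerate}
For a disc the right side is $\Rep(\sfG)$. In general, let $\Loc(V)$ be the derived stack of $\sfG$-local systems on $V$. Let $\Perf^{\taut}(\Loc(V))$ be the thick subcategory of perfect complexes generated by the vector bundles attached to representations of $\sfG$ at points of $V$. We deduce that
\begin{enumerate}\setcounter{enumi}{1}
\item\label{Result2} if $V$ is $X$ or the complement of a finite set, then
\[\ush_{\Nilp}(\Omega_V) \; \simeq \; \Ind\Perf^{\taut}(\Loc(V)).\]
\end{enumerate}
Over a field of characteristic zero the right side is $\QCoh(\Loc(V))$.

Thus \eqref{Result2} is a microlocal form of the tempered Betti correspondence of \cite{BN18}. It holds in every genus and with no prime inverted. The proof uses geometric Satake \cite{MV07}, the geometric Casselman--Shalika formula \cite{FGV01, BGMRR19}, and local constancy of Hecke operators \cite{NY19}. It is independent of the proof of the geometric Langlands conjecture \cite{GLC}.

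If we do invoke \cite{GLC}, the theorem of F\ae rgeman and Raskin becomes an equivalence of categories. Namely
\begin{enumerate}\setcounter{enumi}{2}
\item\label{Result3} for $k = \bC$, microlocalization identifies the tempered quotient of $\Shv_{\Nilp}(\Bun)$ with $\ush_{\Nilp}(\Omega_X)$.
\end{enumerate}
We do not prove \eqref{Result3} over the integers. Because of \eqref{Result2}, the tempered Betti conjecture for sheaves with integer coefficients is equivalent to \eqref{Result3} for $k = \bZ$, an assertion in which the dual group no longer appears.

As far as we know, \eqref{Result1} and \eqref{Result2} are new even for complex coefficients. They are not formal consequences of \cite{FR25, GLC}, since microsheaves on an open set need not form a quotient of the category of sheaves. Microsheaves are a model for the A-branes of \cite{KW07}. Those on stable Higgs bundles were studied by Shende \cite{Sh21} and by Nadler and Shende \cite{NS23}, who proved invariance under deformation of the curve. The same invariance for $\Shv_{\Nilp}(\Bun)$ was proved microlocally in \cite{FK26}. Related equivalences for particular moduli spaces in genus zero appear in \cite{BBMY26, BHOS26}.

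The proof has three steps. First, a generically regular Higgs field has only finitely many irregular points. So both sides of \eqref{Result1} are sheaves of categories on the space of finite subsets of $X$, and it is enough to compare stalks. Second, we stratify the nilpotent cone by the height of the divisor of a Higgs field. A K\"unneth formula shows that each stratum adds finitely many copies of $\Mod_k$ to the stalk, by recollement. Third, a microlocal Casselman--Shalika formula matches this recollement with the highest weight structure of $\Rep(\sfG)$.

Several ideas come from elsewhere. The strata and their contraction are from \cite{BD91} and Section 7 of \cite{Ta26}. Hyperbolic symmetry \cite{Br03} was applied to the Kostant point by Nadler and Taylor \cite{NT24}, and Propositions \ref{Kunneth} and \ref{MicroCS} develop their idea. The link between the other fixed points and Hecke operators appears in \cite{HH22}. Recollements attached to attracting Lagrangians are familiar from category $\cO$, see for example \cite{BDMN24, CGH24}.

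\section{Hyperbolic localization of microsheaves}
In this section we prove the K\"unneth formula. It expresses the local cohomology of $\uhom$ along a repelling Lagrangian in terms of the two arguments separately.

\subsection*{Conventions}
Categories are stable $k$-linear $\infty$-categories, and functors are derived. We write $\Shv(Y)$ for all complexes of sheaves of $k$-modules in the analytic topology, and $\LS(Y)$ for the locally constant ones. The microlocal theory of \cite{KS90} applies to unbounded complexes by \cite{RS18}. Holomorphic and real covectors are identified by taking real parts. The symbol $\approx$ denotes an isomorphism up to a shift that does not depend on the sheaves involved.

A sheaf is weakly constructible if it is locally constant along a subanalytic stratification. Stalks need not be finitely generated, so we dualize with $k^\vee \coloneqq \bQ/\bZ$ if $k = \bZ$, and with $k^\vee \coloneqq k$ if $k$ is a field. Write $\bD \coloneqq \sHom(-, \omega_Y \otimes k^\vee)$. Locally a weakly constructible sheaf is a finite extension of constant sheaves on simplices. Hence the usual compatibilities of Verdier duality, other than biduality, hold for $\bD$. It kills no nonzero weakly constructible sheaf.

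For a real function $g$, with zero locus $i \colon \{g = 0\} \to Y$, define vanishing cycles by
\beq\label{Vanishing} \phi_g F \coloneqq i^*\Gamma_{\{g \geq 0\}}F \simeq i^!(F_{\{g \leq 0\}}).\eeq
On a manifold, the stalk at $y$ vanishes unless $dg_y \in \SSup(F)$. The two formulas give $\bD\phi_g \simeq \phi_{-g}\bD$ on weakly constructible sheaves. For holomorphic $g$ we abbreviate $\phi_{\Real g}$ to $\phi_g$.

\subsection*{Microsheaves}
For a real analytic manifold $Y$, let $\ush$ be the sheaf of categories on $T^*Y$ associated to the presheaf
\[\Omega \; \mapsto \; \Shv(Y)/\{F : \SSup(F) \cap \Omega = \emptyset\}.\]
For a closed conic subanalytic Lagrangian $\Sigma \subset \Omega$, let $\ush_\Sigma(\Omega)$ consist of the objects supported on $\Sigma$. We use the following standard facts. See Chapters 6 and 7 of \cite{KS90}, Part X of \cite{Gu23}, Section 3 of \cite{Na16}, and Section 6 of \cite{NS20}.
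\begin{enumerate}[label=(M\arabic*)]
\item\label{M1} The sheaf of morphisms between two microsheaves is $\uhom$.
\item\label{M2} The category $\ush_\Sigma(\Omega)$ is idempotent complete, and each germ of an object is represented by a weakly constructible sheaf.
\item\label{M3} Germs of contact transformations can be quantized, compatibly with $\uhom$ and with simple objects.
\item\label{M4} If $\Sigma$ is smooth and $L \in \ush_\Sigma(\Omega)$ is simple, then $N \mapsto L \otimes N$ is an equivalence $\LS(\Sigma) \simeq \ush_\Sigma(\Omega)$, with inverse $\uhom(L, -)$.
\end{enumerate}
Here `simple' means that every microstalk is a shift of $k$.

Microsheaves pull back along submersions, compatibly with $\uhom$. On a smooth stack we define $\ush_\Sigma(\Omega)$ as the limit over smooth charts. Then $\uhom$ is a conic sheaf on the cotangent stack, and \ref{M1}, \ref{M2}, \ref{M4} remain true, with germs taken in charts.

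\subsection*{The K\"unneth formula}
Let $\bR_{>0}$ act linearly on a real vector space $E = \bigoplus_{i \in \bZ} E_i$, with weight $i$ on $E_i$. Let $\theta$ be the generating vector field. Let $\xi$ be a linear function of weight one, that is $\xi(ty) = t\xi(y)$. Then $p \coloneqq (0, \xi)$ lies on $W \coloneqq T^*_{E_{\leq 0}}E$.
\begin{enumerate}
\item[-] A sheaf $F$ is `balanced' at $p$ if all covectors in $\SSup(F)$ near $p$ annihilate $\theta$.
\item[-] Let $c^*_\xi F$ and $c^!_\xi F$ be the stalk and the costalk at $p$ of the sheaf $\mu_{E_{\leq 0}}F = \uhom(k_{E_{\leq 0}}, F)$ on $W$.
\end{enumerate}
These notions depend only on the microlocal germ of $F$ at $p$. This matters because a microsheaf does not come with an equivariant representative.

\begin{proposition}\label{Kunneth}
Suppose that $\xi \neq 0$. If $F$ and $F'$ are weakly constructible and balanced at $p$, then naturally in $F$ and $F'$ we have
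\[(\Gamma_W \uhom(F, F'))_p \; \approx \; \Hom(c^!_\xi F, c^*_\xi F').\]
\end{proposition}
\begin{proof}
First we reduce to the case where $E_{\leq 0}$ is a hyperplane. Use coordinates $(y, y', w)$ on $E = E_{\leq 0} \times (E_{>0} \cap \ker \xi) \times \bR$, with $w = \xi$. The rays near $p$ are spanned by covectors $dw - a\,dy - b\,dy'$. The partial Legendre transform
\[q = (y, b), \qquad z = w - b \cdot y'\]
is an equivariant contact transformation. The coordinates $q$ have weights $\leq 0$, and $W$ becomes the conormal bundle of $\{z = 0\}$. A covector annihilates $\theta$ exactly when the contact form there annihilates the generator of the action, so being balanced is preserved. By \ref{M3} we may therefore assume that
\[E = Q \times \bR, \qquad \xi = dz, \qquad \theta = z\partial_z - v, \qquad v = \textstyle\sum a_iq_i\partial_{q_i} \text{ with } a_i \geq 0.\]
Give $Q$ the norm for which the $q_i$ are orthonormal. A covector $\tau\,dz + \sigma\,dq$ near $p$ in either singular support satisfies
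\beq\label{Balanced} \tau z = \langle \sigma, v(q) \rangle.\eeq

Let $H \coloneqq \sHom(\pr_1^*F, \pr_2^!F')$ on $E \times E$, with coordinates $(q, z, q', z')$. Then $\uhom(F, F')$ is the microlocalization of $H$ along the diagonal $\Delta$, and $\SSup(H) \subset (-\SSup(F)) \times \SSup(F')$. For $\epsilon \geq 0$ and $r > 0$ put
\[Z_\epsilon \coloneqq \{z' - z + \epsilon|q' - q| \geq 0\} \quad \text{and} \quad K_r \coloneqq \{|q| \leq r, \ |z| \leq r\} \subset \Delta.\]
The proposition follows from three claims.
\begin{enumerate}[label=(\roman*)]
\item\label{K1} $(\Gamma_W \uhom(F, F'))_p \approx \colim_{r \to 0} \lim_{\epsilon \to 0} \Gamma(K_r, \Gamma_{Z_\epsilon}H)$.
\item\label{K2} $\Gamma(K_r, \Gamma_{Z_0}H) \to \Gamma(K_r, \Gamma_{Z_\epsilon}H)$ is an isomorphism for all small $r$ and $\epsilon$.
\item\label{K3} $(\Gamma_{Z_0}H)_0 \approx \Hom(c^!_\xi F, c^*_\xi F')$.
\end{enumerate}

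We prove \ref{K1}. By \eqref{Balanced} we may replace $W$ by $\{\sigma = 0\}$. Write $(\dot q, \dot z)$ for the normal coordinates to $\Delta$. The Fourier--Sato transform takes the constant sheaf on the half space $\{\dot z \geq 0\}$ to a shift of the constant sheaf on the ray $\{\sigma = 0, \tau > 0\}$. So the left side of \ref{K1} is, up to a shift, the colimit over neighborhoods $U \subset \Delta$ of the origin of the fiber of
\[\Gamma(U, H|_\Delta) \to \Gamma(U \times \{\dot z < 0\}, \nu_\Delta H) = \lim_{\epsilon} \Gamma(U \times \{\dot z < -\epsilon|\dot q|\}, \nu_\Delta H).\]
By Theorem 4.2.3 of \cite{KS90}, the term indexed by $\epsilon$ is the colimit of $\Gamma(O, H)$ over the open sets $O$ whose complement has normal cone disjoint from $U \times \{\dot z < -\epsilon|\dot q|\}$. For any neighborhood $\widetilde U$ of $U$, the set $\widetilde U - Z_\epsilon$ is such an $O$. Conversely each such $O$ contains some $\widetilde U - Z_{2\epsilon}$. Hence the fiber is $\lim_\epsilon \Gamma(U, (\Gamma_{Z_\epsilon}H)|_\Delta)$. The $K_r$ form a basis of neighborhoods of the origin, so \ref{K1} follows.

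We prove \ref{K2}. Fix a small $\kappa > 0$, and let $\epsilon \leq \kappa/2$. For $0 < \delta \leq r/4$ choose a smooth function $\beta$ with $0 \leq \beta' \leq 1$, with $\beta(s) = 0$ for $s \leq \delta$, and with $\beta(s) \geq s - 2\delta$. Put
\[\psi \coloneqq \beta(|q' - q|) + \beta(|q| - r) + \beta(|z| - r),\]
\[g_0 \coloneqq z' - z + \epsilon|q' - q|, \qquad g_1 \coloneqq z' - z + \kappa\psi, \qquad R \coloneqq \{g_0 \geq 0 > g_1\}.\]
On $R$ we have $z' < z$ and $\psi < |q' - q|/2$. Therefore $0 < |q' - q| < 4\delta$ and $|q|, |z| < r + 4\delta$. Also $R$ is open in $Z_\epsilon - Z_0$, and it contains the intersection of that set with a neighborhood of $K_r$. So the cone of the map in \ref{K2} is
\[\colim_{\delta \to 0} \Hom(k_R, H) = \colim_{\delta \to 0} \Gamma(\{g_1 < 0\}, \Gamma_{\{g_0 \geq 0\}}H).\]

Let $g = z' - z + h$ be a convex combination of $g_0$ and $g_1$. We claim that $dg \notin \SSup(H)$ at every point of $R$. Suppose otherwise. Since $|dh| = O(\kappa)$, equation \eqref{Balanced} applies to both components of $dg$. For the first component it gives $|z| = O(\kappa)|q| < r$, so the last term of $\psi$ vanishes near our point. Then $h$ is a nondecreasing function of $|q' - q|$ and $|q|$, and both of these are nondecreasing along the diagonal vector field $v + v'$. Adding the two components gives
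\[0 = (\theta + \theta')g = z' - z - (v + v')h \leq z' - z < 0,\]
a contradiction.

By the claim and Proposition 5.4.14 of \cite{KS90}, $dg_1$ avoids the singular support of $\Gamma_{\{g_0 \geq 0\}}H$ on $\{g_1 < 0\}$. The map $g_1 \colon R \to (-\infty, 0)$ is proper and bounded below. So the microlocal Morse lemma, Corollary 5.4.19 of \cite{KS90}, gives $\Hom(k_R, H) = 0$.

Finally we prove \ref{K3}. Compute the stalk using neighborhoods $(B \times J)^2$, where $B \subset Q$ is a small ball and $J$ is a much smaller interval. The sheaves $z_!(F|_{B \times J})$ and $z_*(F'|_{B \times J})$ are locally constant on $J - 0$. So the pushforward of $H$ to $J^2$ is constructible for the stratification by the signs of $z$ and $z'$. It therefore has the same sections on $\{z' < z\}$ as on $\{z > 0\} \cup \{z' < 0\}$. Hence
\begin{align*}
\Gamma_{Z_0}((B \times J)^2, H) &\simeq \Gamma_{\{z \leq 0 \leq z'\}}((B \times J)^2, H) \\
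&\simeq \Hom(\Gamma_c(B \times J, F_{\{z \leq 0\}}), \Gamma_{\{z' \geq 0\}}(B \times J, F')).
\end{align*}
By weak constructibility the two arguments stabilize. By \eqref{Vanishing} they stabilize to the costalk of $\phi_zF$ and the stalk of $\phi_zF'$ at the origin. Since $\phi_z$ is the restriction of $\mu_Q$ to $\tau = 1$, this proves \ref{K3}.
\end{proof}

\subsection*{Computing the stalk}
The next lemma collects the properties of $c^*_\xi$ needed in Proposition \ref{MicroCS}. The covectors may be zero, except in \ref{Stalk1}.

\begin{lemma}\label{Stalk}
Let $F$ be weakly constructible and $J$ be constructible.
\begin{enumerate}[label=(\alph*)]
\item\label{Stalk1} Let $g$ be an analytic function of weight one with $dg_0 = \xi \neq 0$. If $F$ is balanced at $p$, then $(\Gamma_{E_{\leq 0}}\phi_gF)_0 \approx c^*_\xi F$.
\item\label{Stalk2} On a product, $c^*_{(\xi, \xi')}(F \boxtimes J) \simeq c^*_\xi F \otimes c^*_{\xi'}J$.
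\item\label{Stalk3} We have $c^*_{-\xi}\bD F \approx \Hom(c^!_\xi F, k^\vee)$.
\item\label{Stalk4} If $J$ is $\bR_{>0}$-equivariant and its support meets $E_0$ only at the origin, then $c^*_\xi J \approx \Gamma_c(\{y \in E_{>0} : \xi(y) \leq 0\}, J)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For \ref{Stalk1}, note that $g$ vanishes on $E_{\leq 0}$ and that $L \coloneqq k_{\{g = 0\}}$ is balanced. The sheaf $\mu_{E_{\leq 0}}L$ is a shifted constant sheaf on a submanifold, so $c^!_\xi L \approx k$. The restriction of $\uhom(L, F)$ along $dg$ is $\phi_gF$, and $dg$ meets $W$ exactly over $E_{\leq 0}$. Now apply Proposition \ref{Kunneth}.

For \ref{Stalk2}, a stalk of the specialization of a weakly constructible sheaf is computed by sections over a small closed ball in a nearby fiber of the deformation to the normal cone. So specialization commutes with external products. The Fourier--Sato transform does too, by Proposition 3.7.15 of \cite{KS90}.

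Part \ref{Stalk3} holds because microlocalization commutes with duality, up to a shift and the antipodal map. See Proposition 8.4.13 of \cite{KS90}.

For \ref{Stalk4}, put $J' \coloneqq J_{\{\xi \leq 0\}}$. Then $c^*_\xi J \approx (\Gamma_{E_{\leq 0}}J')_0$. For $\xi \neq 0$ this is \ref{Stalk1} with \eqref{Vanishing}, and for $\xi = 0$ it is Theorem 4.3.2 of \cite{KS90}. Choose positive definite polynomials $h_-$ on $E_{<0}$ and $h_+$ on $E_{>0}$, of opposite weights. Near the origin, the map $(h_-, h_+)$ is proper on the support of $J$. The pushforward of $J'$ is constructible, and locally constant along the hyperbolas $h_-h_+ = \text{const}$. So near the origin it is constructible for the four faces of the closed quadrant. Such a sheaf has the same sections on $\{h_+ > 0\}$ as on $\{h_+ > 0 = h_-\}$. On the support of $J$ the equation $h_- = 0$ cuts out $E_{>0}$. Therefore $(\Gamma_{E_{\leq 0}}J')_0$ is the costalk of $J'|_{E_{>0}}$ at the origin, which is $\Gamma_c(E_{>0}, J')$ by equivariance.
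\end{proof}

\subsection*{Contraction}
We also use the contraction principle, in the following form.

\begin{lemma}\label{Contraction}
Let the multiplicative monoid $[0, 1]$ act continuously on an analytic space or stack $Y$. Suppose that $0$ acts by $s\pi$, where $\pi \colon Y \to Y^0$ has a section $s$ fixed by the action. If $F$ is locally constant along the orbits of $(0, 1]$, then $\Gamma(Y, F) \simeq \Gamma(Y^0, s^*F)$.
\end{lemma}
\begin{proof}
Pull $F$ back to $[0, 1] \times Y$. By proper base change, its sections agree with the sections on $0 \times Y$. Restricting to $1 \times Y$ gives a map $\Gamma(Y^0, s^*F) \to \Gamma(Y, \pi^*s^*F) \to \Gamma(Y, F)$. By construction both of its composites with $s^*$ are the identity.
\end{proof}

\section{The generically regular locus}
We now stratify the generically regular nilpotent cone, construct a simple microsheaf along each stratum, and apply Proposition \ref{Kunneth}.

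\subsection*{Notation}
Fix $T \subset B \subset G$, with unipotent radical $N$ and opposite $N^-$. Identify $\frg$ with its dual by the Killing form. Let $\rho$ be half the sum of the positive coroots. The `height' of a coweight is $|\lambda| \coloneqq \sum_{\alpha > 0}\langle \alpha, \lambda \rangle$. The height of a coweight valued divisor $D = \sum \lambda_x x$ is $|D| \coloneqq \sum |\lambda_x|$.

Let $\omega$ be the canonical bundle of $X$. Define $T$-bundles $P_0 \coloneqq \rho(\omega^{-1})$ and $P_D \coloneqq P_0(D)$. If $D$ is dominant, then for each simple root $\alpha$ the line bundle $\alpha(P_D) \otimes \omega = \cO(\langle \alpha, D \rangle)$ has a canonical section. The sum of these sections is a Higgs field $\varphi_D$. Put $p_D \coloneqq (P_D, \varphi_D)$. The point $p_0$ is the Kostant point.

Let $\Nilp^{\reg} \coloneqq \Nilp \cap \Omega_X$. A point $(P, \varphi)$ of it has a unique $B$-reduction such that $\varphi \in H^0(\frn_P \otimes \omega)$. The simple root components of $\varphi$ define a dominant divisor, whose support is the set where $\varphi$ is irregular.
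\begin{enumerate}
\item[-] Let $\Nilp^n$ and $\Nilp^{\leq n}$ be the loci where this divisor has height $n$ and height $\leq n$.
\item[-] Let $\Conf^n$ be the variety of dominant divisors of height $n$. It is a finite disjoint union of products of symmetric powers of $X$.
\item[-] Let $\overline{\Bun}{}^n_B$ classify $G$-bundles $P$ with an invertible subsheaf $\cL \subset \wedge^{\dim \frn}\frg_P$ of degree $n + \deg \frn_{P_0}$, such that $\cL$ lands in the cone over $G/B$. It is projective over $\Bun$.
\item[-] Let $\Bun^n_B \subset \overline{\Bun}{}^n_B$ be the open locus where $\cL$ is a subbundle. It is a union of components of $\Bun_B$.
\end{enumerate}

\subsection*{The strata}
The geometry in the next lemma is known, see Section 2.10.3 of \cite{BD91} and Section 7 of \cite{Ta26}.

\begin{lemma}\label{Strata}
The locus $\Nilp^{\leq n}$ is open in $\Nilp$, and $\Nilp^n$ is a smooth Lagrangian closed in it. The monoid $\bC$ acts on $\Nilp^n$ over $\Conf^n$ and contracts it to the section $D \mapsto p_D$. A scalar $t \neq 0$ acts by scaling the Higgs field by $t^{-1}$.
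\end{lemma}
\begin{proof}
Consider the triples $(P, \cL, \varphi)$ with $(P, \cL) \in \overline{\Bun}{}^n_B$ and $\varphi \wedge \cL = 0$. They form a stack proper over $T^*\Bun$. Its image $Y^n \subset \Nilp$ is closed, and meets $\Nilp^{\reg}$ in the locus of height $\geq n$. This proves openness.

Over $\Nilp^{\leq n}$ the subsheaf $\cL$ is a subbundle and is determined by $\varphi$. The projection is also unramified there, since $\ad_\varphi \colon \frg/\frb \to \frg/\frn$ is generically injective. So it is a closed embedding with image $\Nilp^n$. The tangent complex is $\Gamma(X, \frb_P \to \frn_P \otimes \omega)[1]$. The cokernel of the differential $\ad_\varphi$ is torsion, so $\Nilp^n$ is smooth of dimension $\dim \Bun$. It is Lagrangian because it is the conormal of $\Bun^n_B \to \Bun$.

The action is induced by $\Ad_{\rho(t)}$ on $B$ and $t^{-1}\Ad_{\rho(t)}$ on $\frn$. Both extend to $t = 0$.
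\end{proof}

\subsection*{Eisenstein series}
Let $\Eis_n \in \Shv(\Bun)$ be the $!$-pushforward of the constant sheaf on $\Bun^n_B$. It is constructible. Its nilpotence goes back to \cite{Gi95}. We include a proof that works for all coefficients.

\begin{lemma}\label{Eisenstein}
The sheaf $\Eis_n$ is nilpotent. Its singular support misses $\Nilp^{\leq n-1}$, and it is simple along $\Nilp^n$.
\end{lemma}
\begin{proof}
Take a small chart $U \to \Bun$. Embed $Z \coloneqq U \times_{\Bun} \overline{\Bun}{}^n_B$ in $U \times \bP^m$, and let $Z^\circ \subset Z$ be the preimage of $\Bun^n_B$. If $\varphi \in \SSup(\Eis_n)$, then by properness $(\varphi, 0) \in \SSup(k_{Z^\circ})$ at some point $z \in Z$.

Choose $y \in X$ at which the subsheaf $\cL$ attached to $z$ is a subbundle. Near $z$, trivialize the resulting $B$-bundle on the formal disc at $y$. For $\zeta \in \frb((t))$, regluing at $y$ by $\exp(\varepsilon\zeta)$ is a first order deformation of the smooth map $Z \to \overline{\Bun}{}^n_B$. It lifts to a vector field on $Z$ near $z$. The deformation does not change the subscheme where $\cL$ degenerates, so the flow preserves $Z^\circ$. Hence $\SSup(k_{Z^\circ})$ annihilates this vector field, which says that $\Res_y\langle \varphi, \zeta \rangle = 0$. As $\zeta$ is arbitrary, $\varphi \wedge \cL = 0$. Thus $\SSup(\Eis_n)$ is contained in the set $Y^n$ from the previous proof.

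If $\varphi \in \Nilp^n$, then $z$ is unique and lies in the manifold $Z^\circ$. Let $h$ be a holomorphic function on $U$ whose differential meets $\Nilp^n$ transversely at $\varphi$. The critical scheme of $h$ on $Z^\circ$ near $z$ is this transverse intersection, so $z$ is a nondegenerate critical point. By proper base change the stalk of $\phi_h\Eis_n$ is a shift of $k$.
\end{proof}

\subsection*{Hyperbolic charts}
Let $D$ be a dominant divisor. Choose $y \in X$ and $m \gg 0$, and consider $G$-bundles with a trivialization along $my$. A trivialization of the $T$-bundle $P_D$ gives a point $u_D$, near which this moduli stack is a smooth variety $U_D$ with tangent space $H^1(X, \frg_{P_D}(-my))$.

The group $\bC^\times$ acts on the level structure through $\rho$ and fixes $u_D$. We normalize the sign so that the root space of $\alpha$ has weight $-\langle \alpha, \rho \rangle$. We linearize the action near $u_D$. Here and below, a holomorphic germ is called equivariant if it is $S^1$-equivariant. Observe that
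\begin{enumerate}
\item[-] the covector $\varphi_D$ has weight one,
\item[-] the subspace $(U_D)_{\leq 0}$ is the germ of the moduli of $B$-bundles with a trivialization along $my$,
\item[-] every covector coming from $T^*\Bun$ annihilates $\theta$.
\end{enumerate}
So a nilpotent microsheaf $A$ defined near $p_D$ gives a balanced germ on $U_D$. Write $c^*_DA$ and $c^!_DA$ for the resulting complexes.

\begin{proposition}\label{LocalHom}
Let $|D| = n$ and let $i \colon \Nilp^n \to \Nilp$ be the inclusion. For nilpotent microsheaves $A$ and $A'$ defined near $p_D$,
\[(i^!\uhom(A, A'))_{p_D} \; \approx \; \Hom(c^!_DA, c^*_DA').\]
\end{proposition}
\begin{proof}
The conormal bundle $W$ of $(U_D)_{\leq 0}$ classifies $B$-bundles with level structure and a section of $\frn_P \otimes \omega(my)$. Its intersection $W'$ with the preimage of $\Nilp$ is the locus where the section has no pole. So near $p_D$, the map $W' \to \Nilp$ is a smooth map to $\Nilp^n$ followed by $i$. For smooth maps the two pullbacks agree up to a shift. Hence the left side is, up to a shift, the stalk of $\Gamma_W\uhom$ computed on $U_D$. Apply Proposition \ref{Kunneth}.
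\end{proof}

\section{Localization over the curve}
In this section we turn both sides of the equivalence into sheaves of categories on one space, and we describe their stalks.

\subsection*{The space of finite subsets}
Let $\Ran$ be the set of finite subsets of $X$, including the empty one. Give it the topology with basis $\Ran(V) \coloneqq \{\bx : \bx \subset V\}$, for $V \subset X$ open. Its open sets are closed under passing to subsets. A point $\bx$ has a basis of neighborhoods $\Ran(V)$, where $V$ is a disjoint union of small discs centered at the points of $\bx$.

Sending a Higgs field to its irregular locus is a continuous map $\Omega_X \to \Ran$. For an open set $O \subset \Ran$, let $\Omega^{\leq n}_O$ be its preimage with the nilpotent fields of height $> n$ removed. Then
\[\cB_n(O) \coloneqq \ush_{\Nilp}(\Omega^{\leq n}_O)\]
is a sheaf of categories on $\Ran$, and $\ush_{\Nilp}(\Omega_V) = \lim_n \cB_n(\Ran(V))$.

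\subsection*{Automorphic stalks}
Fix $\bx \in \Ran$. Let $\cD_n$ be the finite set of dominant divisors of height $n$ supported on $\bx$. Write $j^* \colon \cB_{n, \bx} \to \cB_{n-1, \bx}$ for the restriction between stalks, with $\cB_{-1} = 0$.

If $V$ is a union of small discs around $\bx$, then the part of $\Conf^n$ supported in $V$ has one contractible component for each $D \in \cD_n$. By Lemma \ref{Eisenstein}, the image of $\Eis_n$ in $\cB_{n, \bx}$ is accordingly a direct sum of objects $L_D$.

\begin{proposition}\label{AutoStalk}
Let $A, A' \in \cB_{n, \bx}$.
\begin{enumerate}[label=(\alph*)]
\item\label{Auto1} The functor $(N_D) \mapsto \bigoplus L_D \otimes N_D$ is an equivalence from $\prod_{\cD_n}\Mod_k$ to $\ker j^*$.
\item\label{Auto2} We have $c^*_DL_D \approx k \approx c^!_DL_D$. Naturally in $N \in \Mod_k$,
\[\Hom(L_D \otimes N, A) \approx \Hom(N, c^*_DA), \qquad \Hom(A, L_D \otimes N) \approx \Hom(c^!_DA, N).\]
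In particular the inclusion of $\ker j^*$ has both adjoints.
\item\label{Auto3} If $c^*_DA' = 0$ for all $D \in \cD_n$, then $\Hom(A, A') \simeq \Hom(j^*A, j^*A')$.
\item\label{Auto4} The images of nilpotent sheaves on $\Bun$ generate $\cB_{n, \bx}$ as a thick subcategory, and $j^*$ is essentially surjective.
\end{enumerate}
\end{proposition}
\begin{proof}
The kernel consists of the microsheaves supported on $\Nilp^n$. By \ref{M4} and Lemma \ref{Eisenstein} these are local systems on $\Nilp^n$. By Lemma \ref{Strata} they are pulled back from $\Conf^n$. This proves \ref{Auto1}.

By \ref{M1}, the fiber of $\Hom(A, A') \to \Hom(j^*A, j^*A')$ is the colimit over $V$ of the sections of $i^!\uhom(A, A')$ on $\Nilp^n \cap \Omega_V$. This sheaf is conic. By Lemmas \ref{Contraction} and \ref{Strata}, the colimit is the sum of its stalks at the points $p_D$. By Proposition \ref{LocalHom} the fiber is therefore, up to a shift of each summand,
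\beq\label{Fiber} \bigoplus_{D \in \cD_n} \Hom(c^!_DA, c^*_DA').\eeq
This gives \ref{Auto3}. Taking $A = A' = L_D$ shows that $\Hom(c^!_DL_D, c^*_DL_D) \approx k$. Both arguments are perfect complexes, so both are shifts of $k$. The rest of \ref{Auto2} now follows from \eqref{Fiber}.

We prove \ref{Auto4} by induction on $n$. Let $\cT \subset \cB_{n, \bx}$ be the thick subcategory in question. It contains $\ker j^*$, because $L_D \otimes N$ is a summand of $\Eis_n \otimes N$. Let $\cB^\circ \subset \cB_{n, \bx}$ be the right orthogonal of $\ker j^*$. By \ref{Auto2}, it is the common kernel of the $c^*_D$, and every object is an extension of an object of $\cB^\circ$ by an object of $\ker j^*$.

By \ref{Auto3}, $j^*$ is fully faithful on $\cB^\circ$. The category $\cB_{n, \bx}$ is a filtered colimit of idempotent complete categories, so it is idempotent complete. Hence $j^*(\cB^\circ \cap \cT)$ is a thick subcategory of $\cB_{n-1, \bx}$. It contains the images of all nilpotent sheaves, so by induction it is everything. Thus $j^*$ is essentially surjective and $\cB^\circ \subset \cT$. It follows that $\cT = \cB_{n, \bx}$.
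\end{proof}

\subsection*{Spectral stalks}
Following \cite{GKRV22}, we describe the spectral side by compatible systems of local systems on powers of the curve.

For a finite set $I$, let $\cP^I \coloneqq \Perf(B\sfG^I)$. Let $\cP^I_{\leq n}$ consist of the complexes all of whose weights have total height $\leq n$. It is generated by the Weyl modules whose highest weight has height $\leq n$, and also by the corresponding dual Weyl modules. A map $I \to I'$ gives a restriction functor $\cP^I_{\leq n} \to \cP^{I'}_{\leq n}$.

For an open set $O \subset \Ran$, let $O_I \subset X^I$ be its preimage. Let $\cC_n(O)$ be the category of families of exact $k$-linear functors
\[\cP^I_{\leq n} \to \LS(O_I),\]
natural in the finite set $I$. This is a sheaf of categories on $\Ran$.

If $V$ is a union of discs around $\bx$, then $\LS(V^I) = \LS(\bx^I)$. So by the Yoneda lemma, the stalk $\cC_{n, \bx}$ is the category of exact $k$-linear functors $\cF \colon \cP^{\bx}_{\leq n} \to \Mod_k$.

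Regard $D \in \cD_n$ as a dominant weight of $\sfG^{\bx}$, with Weyl module $\Delta_D$ and dual Weyl module $\nabla_D$. Let $\ell_D \in \cC_{n, \bx}$ be the functor of taking the $D$-weight space. Again write $j^*$ for restriction from $n$ to $n - 1$.

\begin{lemma}\label{SpecStalk}
Let $\cF, \cF' \in \cC_{n, \bx}$.
\begin{enumerate}[label=(\alph*)]
\item\label{Spec1} Evaluation at the $\Delta_D$ is an equivalence $\ker j^* \simeq \prod_{\cD_n}\Mod_k$. Its inverse is $(N_D) \mapsto \bigoplus \ell_D \otimes N_D$.
\item\label{Spec2} If $\cF(\nabla_D) = 0$ for all $D \in \cD_n$, then $\cF$ is left orthogonal to $\ker j^*$.
\item\label{Spec3} If $\cF'(\Delta_D) = 0$ for all $D \in \cD_n$, then $\Hom(\cF, \cF') \simeq \Hom(j^*\cF, j^*\cF')$.
\end{enumerate}
\end{lemma}
\begin{proof}
Weyl modules and dual Weyl modules are dual exceptional collections. So for $M \in \cP^{\bx}_{\leq n}$,
\[\ell_D(M) \simeq \Hom(\Delta_D, M) \simeq \Hom(\Hom(M, \nabla_D), k).\]
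The functors $\ell_D$ identify $\cP^{\bx}_{\leq n}/\cP^{\bx}_{\leq n-1}$ with $\prod_{\cD_n}\Perf(k)$, which gives \ref{Spec1}. The Yoneda lemma gives
\[\Hom(\ell_D, \cF') \simeq \cF'(\Delta_D) \quad \text{and} \quad \Hom(\cF, \ell_D \otimes N) \simeq \Hom(\cF(\nabla_D), N).\]
The second formula gives \ref{Spec2}. The first gives \ref{Spec3}, because $j^*$ has a fully faithful left adjoint given by Kan extension.
\end{proof}

\section{Whittaker coefficients of microsheaves}
We now construct a morphism $\Phi \colon \cB_n \to \cC_n$ and compute it on Weyl and dual Weyl modules. On a sheaf, $\Phi$ records the microstalks of all Hecke transforms at the Kostant point. To extend it to microsheaves, we take vanishing cycles on the Hecke stack before pushing forward.

\subsection*{A test function}
Let $U \coloneqq U_0$ be the hyperbolic chart at the Kostant point. Near $p_0$, the preimage $\Sigma \subset T^*U$ of $\Nilp$ is a smooth conic Lagrangian. It is preserved by the action of $\bC^\times$ that combines the action on $U$ with scaling so as to fix $p_0$.

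\begin{lemma}\label{Test}
There is a holomorphic germ $f$ at $u_0$, of weight one and with $df_{u_0} = \varphi_0$, such that the graph of $df$ meets $\Sigma$ cleanly over an invariant submanifold $Z \subset U$.
\end{lemma}
\begin{proof}
Choose an invariant submanifold of $\Sigma$ through $p_0$ whose tangent space is complementary to the vertical part of $T_{p_0}\Sigma$. It projects isomorphically to an invariant submanifold $Z$. Since $\Sigma$ is a conic Lagrangian, it is a section of $T^*_ZU$. Choose $f$ vanishing on $Z$ with $df|_Z$ equal to this section, and replace $f$ by its component of weight one. The intersection of $T_{p_0}\Sigma$ with the tangent space of the graph injects into $T_{u_0}Z$. So the intersection is clean and equals the chosen section.
\end{proof}

From now on shrink $U$ to a small ball about $u_0$. If $A$ is a nilpotent sheaf, then $\phi_fA$ is a local system on $Z$, by Corollary 6.4.3 of \cite{KS90}. Its stalk $\sfw(A)$ at $u_0$ is a shift of the microstalk of $A$ at $p_0$. For field coefficients, it is shown in \cite{NT24} that this is a shift of the Whittaker functional.

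\subsection*{Vanishing cycles on the Hecke stack}
Let $\Hecke_I$ classify a point $\bx \in X^I$ and two $G$-bundles $P$ and $P'$ identified away from $\bx$. Geometric Satake and fusion \cite{MV07}, with the usual sign rule, give functors
\[\sfS \colon \cP^I \to \Shv(\Hecke_I),\]
natural in $I$. We label relative positions so that $P = P_D$ is in position $D$ with respect to $P' = P_0$. Weyl modules go to the standard perverse sheaves on Schubert varieties, and dual Weyl modules go to their Verdier duals. The Hecke transform $M * A \in \Shv(\Bun \times X^I)$ is obtained by pulling $A$ back along $P$, tensoring with $\sfS(M)$, and pushing forward along $(P', \bx)$.

Let $H_I$ be the space of triples $(u, \bx, P)$, where $u \in U$ and $P$ is a modification of the bundle $P_u$ at $\bx$. It has maps $a \colon H_I \to \Bun$ and $b \colon H_I \to U \times X^I$. The map $b$ is proper on the support of each $\sfS(M)$. Let $g$ be the pullback of $f$ to $H_I$.

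Let $\Crit_I \subset H_I$ be the closed subset where $df_u$ is a Higgs field $\varphi_u$ on $P_u$, and $\varphi_u$ extends to a Higgs field on $P$. Define
\[\kappa \colon \Crit_I \to T^*\Bun, \qquad (u, \bx, P) \mapsto (P, \varphi_u).\]
The next lemma shows that vanishing cycles for $g$ are microlocal in $A$.

\begin{lemma}\label{Microlocal}
Let $A$ be any sheaf on a chart $U' \to \Bun$. If $\phi_g(\sfS(M) \otimes a^*A)$ has nonzero stalk at $h \in U' \times_{\Bun} H_I$, then $h$ lies over $\Crit_I$ and $\kappa(h) \in \SSup(A)$.
\end{lemma}
\begin{proof}
Locally $U' \times_{\Bun} H_I$ is the product of $U'$, a Beilinson--Drinfeld Grassmannian, and a manifold. The sheaf becomes $A \boxtimes \sfS(M) \boxtimes k$. The singular support of the middle factor is conormal to the orbits of the arc group.

Let $Y$ be the manifold through $h$ on which $\bx$ and the relative position are fixed. If the stalk is nonzero, then $dg|_Y = a^*\eta$ at $h$, for some $\eta \in \SSup(A)$. The manifold $Y$ contains the fibers of both charts, so $df_u$ and $\eta$ come from $T^*\Bun$. It also contains the deformations that reglue $P$ and $P_u$ simultaneously at a point outside $\bx$. Pairing with these shows that the two Higgs fields agree away from $\bx$.
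\end{proof}

The same calculation shows conversely that at a point of $\Crit_I$ we have
\beq\label{OnStratum} dg|_Y = a^*\kappa(h).\eeq
Indeed the tangent space to the stack of pairs in a fixed relative position is $H^1(X, \frg_P \cap \frg_{P'})$, and regluing spans it.

\subsection*{The functor}
By Lemma \ref{Microlocal}, the rule $A \mapsto \phi_g(\sfS(M) \otimes a^*A)|_{\kappa^{-1}(\Omega)}$ is a morphism from the presheaf defining $\ush$ to the sheaf of categories $\Omega \mapsto \Shv(\kappa^{-1}(\Omega))$. So it extends uniquely to $\ush$. It commutes with smooth maps of charts, so it is defined for microsheaves on $T^*\Bun$.

Since $U$ is small, every $\varphi_u$ is regular everywhere. Hence $\kappa(u, \bx, P)$ is regular outside $\bx$. If it is nilpotent with divisor $D$, then $P$ lies in the semi-infinite orbit of $D$, for the $B$-reduction of $P_u$ given by $\varphi_u$. So $|D|$ is at most the height of the relative position of $P$ and $P_u$.

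Therefore $A \in \cB_n(O)$ and $M \in \cP^I_{\leq n}$ determine a sheaf $\sfF_M(A)$ on the part of $H_I$ over $O_I$, supported on $\Crit_I$. Define
\[\Phi(A)(M) \coloneqq (b_*\sfF_M(A))|_{u_0 \times O_I}.\]
For a map $\delta \colon X^{I'} \to X^I$ induced by $I \to I'$, there is a base change morphism $\delta^*\phi_g \to \phi_g\delta^*$. It comes from the Beck--Chevalley transformation for the open embedding of $\{\Real g < 0\}$, so these morphisms are coherently compatible with composition. Thus $\Phi(A)$ is lax natural in $I$. There is a similar morphism for the inclusion of a point of $X^I$.

\begin{lemma}\label{Lisse}
The sheaf $b_*\sfF_M(A)$ is a local system on $Z \times O_I$, and the base change morphisms become isomorphisms after applying $b_*$. Hence $\Phi \colon \cB_n \to \cC_n$ is a morphism of sheaves of categories. It commutes with $j^*$.
\end{lemma}
\begin{proof}
The assertions are local on $\Ran$, and they are stable under cones and retracts in $A$. By Proposition \ref{AutoStalk}\ref{Auto4} we may assume that $A$ is a nilpotent sheaf on $\Bun$. Then $b_*\sfF_M(A) \simeq \phi_f(M * A)$ by properness. The theorem of \cite{NY19} says that the singular support of $M * A$ lies in the product of $\Nilp$ with the zero section of $T^*X^I$. See also Proposition 4 of \cite{Ta26} for integer coefficients. So $M * A$ is locally pulled back from a nilpotent sheaf on $U$, and the assertions follow.
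\end{proof}

\subsection*{The Casselman--Shalika formula}
Fix $x \in X$, with local ring completed to $\cO_x$ and fraction field $F_x$, and trivialize $P_0$ near $x$. Let $\chi \colon N^-(F_x) \to \bC$ be the character with differential $\Res_x\langle \varphi_0, - \rangle$. It descends to the orbit $S \coloneqq N^-(F_x)/N^-(\cO_x)$ of $P_0$ in the affine Grassmannian.

For dominant $\lambda$ and $\mu$, let $J_{\lambda, \mu}$ be the pullback of $\sfS(\Delta_\lambda)$ to $S$ along $P' \mapsto (P_{\mu x}, P')$. We need the following form of the results of \cite{FGV01, BGMRR19}. Betti versions are given in \cite{Sa26} and in Proposition 3 of \cite{Ta26}.

\begin{lemma}\label{CS}
The sheaf $J_{\lambda, \lambda}$ is a shift of the skyscraper $k$ at $P_0$. If $\mu \neq \lambda$, then $\chi_!J_{\lambda, \mu}$ is a constant complex on $\bC$.
\end{lemma}
\begin{proof}
Let $S_\mu$ be the $N^-(F_x)$-orbit of $P_{\mu x}$ in the Grassmannian of modifications of $P_0$. The point $P_{\mu x}$ corresponds to a coweight that is dominant for $N^-$, so $\chi$ also descends to $S_\mu$. The support of $\sfS(\Delta_\lambda)$ meets $S_\lambda$ in the $N^-(\cO_x)$-orbit of $P_{\lambda x}$. This gives the first assertion.

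Pull back to $N^-(F_x)$ and invert. This identifies $\chi_!J_{\lambda, \mu}$ with $\chi_!(\sfS(\Delta_\lambda)|_{S_\mu})$, up to a shift and the sign of $\chi$. The latter complex is constructible and $\bC^\times$-equivariant, and its formation commutes with change of coefficients. So it is enough to treat $k = \bF_\ell$. By Section 6.1 of \cite{BBD82} we may then work over a field of large characteristic. There an equivariant complex on the affine line is constant if its compactly supported cohomology, twisted by the Artin--Schreier sheaf, vanishes.

Theorem 3.9 of \cite{BGMRR19} and its proof show that Iwahori--Whittaker averaging takes $\sfS(\Delta_\lambda)$ to the $!$-extension from a single orbit. After conjugating by $t^\rho$, this averaging is integration against $\chi$ over a subgroup of $N^-(F_x)$, and the orbit lies in $S_\lambda$. Such integration changes the twisted cohomology along $S_\mu$ only by a shift. Hence that cohomology vanishes for $\mu \neq \lambda$.
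\end{proof}

We can now match the two functors of Proposition \ref{AutoStalk} with those of Lemma \ref{SpecStalk}.

\begin{proposition}\label{MicroCS}
Let $A \in \cB_{n, \bx}$ and $D \in \cD_n$.
\begin{enumerate}[label=(\alph*)]
\item\label{CS1} We have $\Phi(A)(\Delta_D) \approx c^*_DA$. For $A = L_D \otimes N$ this is natural in $N$.
\item\label{CS2} If $c^!_DA = 0$, then $\Phi(A)(\nabla_D) = 0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $M \in \cP^{\bx}_{\leq n}$. By Lemma \ref{Lisse} we may form $\sfF \coloneqq \sfF_M(A)$ on the fiber $H$ of $H_{\bx}$ over the tautological point of $X^{\bx}$. The group $\bC^\times$ acts locally on $H$ through the level structure.

First we reduce to the fixed points. The sheaf $b_*\sfF$ is a local system on $Z$, and $Z \cap U_{\leq 0}$ is a submanifold of $Z$. Therefore
\beq\label{Repelling} \Phi(A)(M) \approx (\Gamma_{U_{\leq 0}}b_*\sfF)_{u_0}.\eeq
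Over $U_{\leq 0}$ the bundle $P_u$ has a $B$-reduction, which induces one on every modification $P$. The two underlying $T$-bundles differ by a divisor $C$ supported on $\bx$. This stratifies $b^{-1}(U_{\leq 0})$ by loci $H_C$, finitely many of which meet the support.

As $t \to \infty$, the action contracts $H_C$ to the locus where both bundles are induced from $T$. This locus is a copy of the weight zero part of $U$. Let $z_C \coloneqq (u_0, P_C)$ be its point over $u_0$. The fixed loci for different $C$ are disjoint, so near $z_C$ the stratum $H_C$ is the locus of weights $\leq 0$ in $H$.

The $!$-restriction of $\sfF$ to $H_C$ is locally constant along the orbits of $t \geq 1$. Indeed by Proposition \ref{AutoStalk}\ref{Auto4} it is enough to check this when $A$ is a sheaf on $\Bun$, and then $\sfF$ is equivariant. By Lemma \ref{Contraction}, the complex \eqref{Repelling} therefore has a finite filtration with graded pieces
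\beq\label{Pieces} (\Gamma_{H_C}\sfF)_{z_C}.\eeq
If $C$ is not dominant, then $\varphi_0$ has a pole on $P_C$. In that case $z_C$ is not critical and \eqref{Pieces} vanishes.

Next we compute \eqref{Pieces} for dominant $C$. Here $\kappa(z_C) = p_C$. Pass to $H' \coloneqq U_C \times_{\Bun} H$, with the diagonal action. Near a fixed point, a smooth equivariant map is a product with a linear representation. So this changes \eqref{Pieces} only by a shift. For the same reason, the torsor over $U_C$ of trivializations along a thickening of $\bx$ has an equivariant local section. Using it we get an equivariant isomorphism of germs
\[H' \simeq U_C \times \Gr \times \bC^m,\]
where $\Gr$ is the Grassmannian of modifications of $P_C$ at $\bx$, taken near the point $P_0$.

Represent the germ of $A$ at $p_C$ by a weakly constructible sheaf $A_C$ on $U_C$. Then $\sfF$ becomes $\phi_g(A_C \boxtimes J \boxtimes k)$, where $J$ is the restriction of $\sfS(M)$ to $\Gr$. Replace $\Gr$ by a large Schubert variety. Take an invariant affine neighborhood of $P_0$ with no other fixed point, and embed it in a representation of $\bC^\times$. Extend $g$ to the ambient space as a function of weight one.

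By \eqref{OnStratum}, the differential of $g$ at the fixed point has the form $(\varphi_C, \xi, 0)$. The sheaf $A_C \boxtimes J \boxtimes k$ is balanced there. So Lemma \ref{Stalk}\ref{Stalk1} and \ref{Stalk2} give
\beq\label{Product} (\Gamma_{H_C}\sfF)_{z_C} \approx c^*_CA \otimes c^*_\xi J.\eeq
The locus of positive weights in $\Gr$ is the product $S^{\bx}$ of the $N^-(F_x)$-orbits of $P_0$. The derivative of $g$ along $\zeta \in \frn^-(F_x)$ is the pairing of $\varphi_0$ with the class of $\zeta$ in $H^1(X, \frg_{P_0})$. Up to a universal sign, this is $\Res_x\langle \varphi_0, \zeta \rangle$. A function of weight one on a space with positive weights is determined by its differential at the origin. So $\xi$ restricts to $\pm\chi$ on $S^{\bx}$, where now $\chi$ is summed over $\bx$. Lemma \ref{Stalk}\ref{Stalk4} gives
\beq\label{HalfPlane} c^*_\xi J \approx \Gamma_c(S^{\bx} \cap \{\pm\Real \chi \leq 0\}, J).\eeq

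Now take $M = \Delta_D$. A constant sheaf on a closed half plane has no compactly supported cohomology. So by Lemma \ref{CS}, the complex \eqref{HalfPlane} vanishes for $C \neq D$ and is a shift of $k$ for $C = D$. This holds for either sign. With \eqref{Product} it gives \ref{CS1}. When $A = L_D \otimes N$ we may fix representatives of $L_D$ and tensor them with $N$, and then every step is natural in $N$.

Finally take $M = \nabla_D$, and run the same argument for $\bD\sfF$ in place of $\sfF$. Its pushforward $\bD b_*\sfF$ is again a local system on $Z$. Locally $\bD\sfF$ is a shift of $\phi_{-g}(\bD A_C \boxtimes J^* \boxtimes k)$, where the Verdier dual $J^*$ is the restriction of $\sfS(\Delta_D)$. So the stalk of $\bD b_*\sfF$ at $u_0$ is a shift of $c^*_{-\varphi_D}\bD A_D$. If $c^!_DA = 0$, this vanishes by Lemma \ref{Stalk}\ref{Stalk3}. Then $b_*\sfF$ vanishes near $u_0$, which proves \ref{CS2}.
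\end{proof}

\section{Application to Betti Langlands}
We first show that $\Phi$ is an equivalence. We then identify its target with sheaves on the stack of local systems.

\subsection*{Comparison of stalks}
The results of the last two sections reduce the comparison to a formal induction.

\begin{proposition}\label{Equivalence}
For every $n$, the morphism $\Phi \colon \cB_n \to \cC_n$ is an equivalence of sheaves of categories on $\Ran$.
\end{proposition}
\begin{proof}
We first prove by induction on $n$ that $\Phi$ is an equivalence on the stalk at $\bx$. For $n = -1$ both sides vanish. For the inductive step, note that $\Phi$ is an equivalence between the kernels of $j^*$. This follows from Proposition \ref{AutoStalk}\ref{Auto1} and \ref{Auto2}, Lemma \ref{SpecStalk}\ref{Spec1}, and Proposition \ref{MicroCS}\ref{CS1}.

We check that $\Hom(A, A') \to \Hom(\Phi A, \Phi A')$ is an isomorphism. Using the two adjoints in Proposition \ref{AutoStalk}\ref{Auto2}, it is enough to treat three cases.
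\begin{enumerate}[label=(\roman*)]
\item Suppose that $c^*_DA' = 0$ for all $D \in \cD_n$. Then $\Phi(A')(\Delta_D) = 0$ by Proposition \ref{MicroCS}\ref{CS1}. By Proposition \ref{AutoStalk}\ref{Auto3} and Lemma \ref{SpecStalk}\ref{Spec3}, both sides are unchanged by $j^*$. So the induction hypothesis applies.
\item Suppose that $A' \in \ker j^*$ and $c^!_DA = 0$ for all $D \in \cD_n$. The source vanishes by Proposition \ref{AutoStalk}\ref{Auto2}. The target vanishes by Proposition \ref{MicroCS}\ref{CS2} and Lemma \ref{SpecStalk}\ref{Spec2}.
\item Suppose that $A$ and $A'$ both lie in $\ker j^*$. This case was settled above.
\end{enumerate}

For essential surjectivity, let $\cF \in \cC_{n, \bx}$. Modifying $\cF$ by an object of $\ker j^*$, we may assume that $\cF(\Delta_D) = 0$ for all $D \in \cD_n$. By induction and Proposition \ref{AutoStalk}\ref{Auto4}, there is an $A$ with $j^*\Phi(A) \simeq j^*\cF$. Modifying $A$ in the same way, we may assume that all $c^*_DA$ vanish. Then Lemma \ref{SpecStalk}\ref{Spec3} lifts the isomorphism to $\Phi(A) \simeq \cF$.

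It remains to pass from stalks to sections. The sheaves of morphisms in $\cB_n$ are limits of pushforwards of sheaves from subsets of the cotangent bundles of charts. Those in $\cC_n$ are limits of pushforwards of local systems from the manifolds $O_I$. Sheaves on these finite dimensional spaces are hypercomplete, and hypercompleteness is preserved by pushforwards and limits. So the isomorphism on stalks shows that $\Phi$ is fully faithful on every open set. It is also locally essentially surjective. By full faithfulness the local preimages glue.
\end{proof}

\subsection*{Proof of the equivalence}
The factorization homology $\int_V \Rep(\sfG)$ is the colimit of the constant diagram indexed by the homotopy type of $V$, taken in presentable symmetric monoidal $k$-linear categories. An object $M \in \cP^I$ and a point $\bx \in V^I$ give a compact dualizable object $M_{\bx}$, and these generate.

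\begin{theorem}\label{Main}
For every open $V \subset X$ there is an equivalence
\[\Phi \colon \ush_{\Nilp}(\Omega_V) \xrightarrow{\sim} \int_V \Rep(\sfG)\]
with the following properties.
\begin{enumerate}[label=(\alph*)]
\item\label{Main1} For $V' \subset V$, restriction of microsheaves corresponds to the right adjoint of $\int_{V'}\Rep(\sfG) \to \int_V\Rep(\sfG)$.
\item\label{Main2} For a nilpotent sheaf $A$ on $\Bun$, naturally in $I$, $M$ and $\bx$ we have
\[\Hom(\mathbf{1}, \Phi(A) \otimes M_{\bx}) \simeq \sfw((M * A)|_{\bx}).\]
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\cC(V)$ be the category of families of exact $k$-linear functors $\cP^I \to \LS(V^I)$, natural in $I$. Taking the limit over $n$ in Proposition \ref{Equivalence} gives $\ush_{\Nilp}(\Omega_V) \simeq \cC(V)$.

We recall from \cite{GKRV22} why $\cC(V)$ is the category of colimit preserving $k$-linear functors $\int_V\Rep(\sfG) \to \Mod_k$. Both categories make sense for any homotopy type $V$. Both turn sifted colimits in $V$ into limits. They agree naturally on finite sets by the Yoneda lemma, and homotopy types are freely generated by finite sets under sifted colimits.

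The category $\int_V\Rep(\sfG)$ has compact unit and is generated by compact dualizable objects. So $\cF \mapsto \Hom(\mathbf{1}, \cF \otimes -)$ identifies it with this category of functors. Under the identification, precomposition with a symmetric monoidal functor becomes its right adjoint. This gives the equivalence and \ref{Main1}. Part \ref{Main2} is the formula $b_*\sfF_M(A) \simeq \phi_f(M * A)$ from Lemma \ref{Lisse}.
\end{proof}

\subsection*{Local systems}
To obtain \eqref{Result2} we compare factorization homology with $\Loc(V)$. In characteristic zero this is due to \cite{BFN10}. In general we follow Sections VIII.5 and X.3 of \cite{FS21}.

\begin{corollary}\label{LocalSystems}
Let $V$ be $X$ or the complement of a finite set. Then
\[\ush_{\Nilp}(\Omega_V) \simeq \Ind\Perf^{\taut}(\Loc(V)).\]
If $k$ is a field of characteristic zero, this is $\QCoh(\Loc(V))$.
\end{corollary}
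\begin{proof}
The last assertion is \cite{BFN10}. For the first, we must show that the natural functor from compact objects of $\int_V\Rep(\sfG)$ to $\Perf(\Loc(V))$ is fully faithful.

Regard $\cO(\sfG^r)$, with the conjugation action, as the algebra in $\Rep(\sfG)$ given by the union of its finitely generated subrepresentations. Suppose that $V$ is homotopy equivalent to a wedge of $r$ circles. By the Barr--Beck theorem, $\int_V\Rep(\sfG)$ is the category of $\cO(\sfG^r)$-modules in $\Rep(\sfG)$, as in Section X.3 of \cite{FS21}. Rational cohomology commutes with filtered unions, so for $M \in \Perf(B\sfG)$,
\beq\label{Cohomology} \Hom_{\Rep(\sfG)}(\mathbf{1}, M \otimes \cO(\sfG^r)) \simeq \Gamma(\sfG^r/\sfG, M).\eeq
This is the required full faithfulness.

The closed surface $X$ of genus $\gamma$ is obtained from a wedge of $2\gamma$ circles by attaching a disc. So $\int_X\Rep(\sfG)$ is the category of modules over $R \coloneqq \cO(\sfG^{2\gamma}) \otimes_{\cO(\sfG)} k$, where the tensor product is formed in $\Rep(\sfG)$. We must show that
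\[\Hom_{\Rep(\sfG)}(\mathbf{1}, M \otimes R) \to \Gamma(\Loc(X), M)\]
is an isomorphism. Both sides commute with base change from $k$ to a field, so we may assume that $k$ is an algebraically closed field.

The group $\sfG$ is simply connected. In this case it is shown in Section VIII.5 of \cite{FS21} that the structure sheaf of the identity lies in the thick subcategory of $\Perf(\sfG/\sfG)$ generated by representations. Thus $k$ is a compact $\cO(\sfG)$-module in $\Rep(\sfG)$. So $R$ lies in the thick subcategory generated by the objects $M' \otimes \cO(\sfG^{2\gamma})$, and we conclude by \eqref{Cohomology}.
\end{proof}

\subsection*{The tempered category}
Only the following corollary depends on the geometric Langlands conjecture. Write $\Nilp^{\irreg} \coloneqq \Nilp - \Nilp^{\reg}$.

\begin{corollary}\label{Tempered}
For $k = \bC$, restriction to $\Omega_X$ induces an equivalence
\[\Shv_{\Nilp}(\Bun)/\Shv_{\Nilp^{\irreg}}(\Bun) \xrightarrow{\sim} \ush_{\Nilp}(\Omega_X).\]
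\end{corollary}
\begin{proof}
Consider the composite $\Shv_{\Nilp}(\Bun) \to \ush_{\Nilp}(\Omega_X) \simeq \QCoh(\Loc(X))$. By Theorem \ref{Main}\ref{Main2} and \cite{NT24}, it records the Whittaker functional of all Hecke transforms. So it is the coarse Langlands functor, up to a shift and the normalization of geometric Satake. By \cite{GLC}, that functor is an equivalence onto $\IndCoh_{\Nilp}(\Loc(X))$ followed by the quotient functor to $\QCoh(\Loc(X))$. Hence restriction to $\Omega_X$ is a Verdier quotient. Its kernel consists of the sheaves whose singular support misses $\Omega_X$.
\end{proof}

\begin{remark}
Let $k$ be arbitrary and $V$ be nonempty. The image of $\int_V\Rep(\sfG)$ generates $\int_X\Rep(\sfG)$, so by Theorem \ref{Main}\ref{Main1} restriction from $\Omega_X$ to $\Omega_V$ is conservative. Thus if the singular support of a nilpotent sheaf contains one generically regular Higgs field, then it contains one that is regular outside any prescribed disc. For $V = X - x$ this recovers the independence of the point in Theorem 3 of \cite{Ta26}, in the unramified case.
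\end{remark}

\begin{thebibliography}{BGMRR19}

\bibitem[BBD82]{BBD82} A. Beilinson, J. Bernstein, and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[BBMY26]{BBMY26} R. Bezrukavnikov, P. Boixeda Alvarez, M. McBreen, and Z. Yun, \emph{Affine Springer fiber and the small quantum group}, arXiv:2604.11966.

\bibitem[BD91]{BD91} A. Beilinson and V. Drinfeld, \emph{Quantization of Hitchin's integrable system and Hecke eigensheaves}, preprint.

\bibitem[BDMN24]{BDMN24} G. Bellamy, C. Dodd, K. McGerty, and T. Nevins, \emph{Lagrangian skeleta and Koszul duality on bionic symplectic varieties}, arXiv:2407.13286.

\bibitem[BFN10]{BFN10} D. Ben-Zvi, J. Francis, and D. Nadler, \emph{Integral transforms and Drinfeld centers in derived algebraic geometry}, J. Amer. Math. Soc. 23 (2010).

\bibitem[BGMRR19]{BGMRR19} R. Bezrukavnikov, D. Gaitsgory, I. Mirkovi\'c, S. Riche, and L. Rider, \emph{An Iwahori--Whittaker model for the Satake category}, J. \'Ec. polytech. Math. 6 (2019).

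\bibitem[BHOS26]{BHOS26} J. Beimler, M. Hu, W. Olsen, and V. Shende, \emph{Mirror symmetry for the Painlev\'e character varieties}, arXiv:2606.04965.

\bibitem[BN18]{BN18} D. Ben-Zvi and D. Nadler, \emph{Betti geometric Langlands}, arXiv:1606.08523.

\bibitem[Br03]{Br03} T. Braden, \emph{Hyperbolic localization of intersection cohomology}, Transform. Groups 8 (2003).

\bibitem[CGH24]{CGH24} L. C\^ot\'e, B. Gammage, and J. Hilburn, \emph{Hypertoric Fukaya categories and categories O}, arXiv:2406.01379.

\bibitem[FGV01]{FGV01} E. Frenkel, D. Gaitsgory, and K. Vilonen, \emph{Whittaker patterns in the geometry of moduli spaces of bundles on curves}, Ann. of Math. 153 (2001).

\bibitem[FK26]{FK26} J. F\ae rgeman and M. Kj\ae rsgaard, \emph{Local constancy of the Betti automorphic category over the moduli of curves}, arXiv:2610.12384.

\bibitem[FR25]{FR25} J. F\ae rgeman and S. Raskin, \emph{Non-vanishing of geometric Whittaker coefficients for reductive groups}, J. Amer. Math. Soc. 38 (2025).

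\bibitem[FS21]{FS21} L. Fargues and P. Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem[Gi95]{Gi95} V. Ginzburg, \emph{Perverse sheaves on a loop group and Langlands' duality}, arXiv:alg-geom/9511007.

\bibitem[GKRV22]{GKRV22} D. Gaitsgory, D. Kazhdan, N. Rozenblyum, and Y. Varshavsky, \emph{A toy model for the Drinfeld--Lafforgue shtuka construction}, Indag. Math. 33 (2022).

\bibitem[GLC]{GLC} D. Arinkin, D. Beraldo, J. Campbell, L. Chen, J. F\ae rgeman, D. Gaitsgory, K. Lin, S. Raskin, and N. Rozenblyum, \emph{Proof of the geometric Langlands conjecture} I--V, a series of five preprints by subsets of these authors (2024).

\bibitem[Gu23]{Gu23} S. Guillermou, \emph{Sheaves and symplectic geometry of cotangent bundles}, Ast\'erisque 440 (2023).

\bibitem[HH22]{HH22} T. Hausel and N. Hitchin, \emph{Very stable Higgs bundles, equivariant multiplicity and mirror symmetry}, Invent. Math. 228 (2022).

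\bibitem[KS90]{KS90} M. Kashiwara and P. Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

\bibitem[KW07]{KW07} A. Kapustin and E. Witten, \emph{Electric-magnetic duality and the geometric Langlands program}, Commun. Number Theory Phys. 1 (2007).

\bibitem[MV07]{MV07} I. Mirkovi\'c and K. Vilonen, \emph{Geometric Langlands duality and representations of algebraic groups over commutative rings}, Ann. of Math. 166 (2007).

\bibitem[Na16]{Na16} D. Nadler, \emph{Wrapped microlocal sheaves on pairs of pants}, arXiv:1604.00114.

\bibitem[NS20]{NS20} D. Nadler and V. Shende, \emph{Sheaf quantization in Weinstein symplectic manifolds}, arXiv:2007.10154.

\bibitem[NS23]{NS23} D. Nadler and V. Shende, \emph{Invariance of microsheaves on stable Higgs bundles}, arXiv:2301.01342.

\bibitem[NT24]{NT24} D. Nadler and J. Taylor, \emph{The Whittaker functional is a shifted microstalk}, arXiv:2206.09216.

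\bibitem[NY19]{NY19} D. Nadler and Z. Yun, \emph{Spectral action in Betti geometric Langlands}, Israel J. Math. 232 (2019).

\bibitem[RS18]{RS18} M. Robalo and P. Schapira, \emph{A lemma for microlocal sheaf theory in the $\infty$-categorical setting}, Publ. Res. Inst. Math. Sci. 54 (2018).

\bibitem[Sa26]{Sa26} C. Sandvik, \emph{A Betti geometric Casselman--Shalika equivalence}, arXiv:2604.01423.

\bibitem[Sh21]{Sh21} V. Shende, \emph{Microsheaves from Hitchin fibers via Floer theory}, arXiv:2108.13571.

\bibitem[Ta26]{Ta26} J. Taylor, \emph{The tilting property of Whittaker averaged central sheaves}, arXiv:2606.25387.

\end{thebibliography}
\end{document}
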